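\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Nod}{Nod}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Pleijel's nodal domain theorem on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the nodal domains of eigenfunctions of a sub-Laplacian that is symmetric with respect to a smooth measure. On every equiregular sub-Riemannian manifold of dimension $d\ge2$, the $j$th eigenfunction has at most $(\gamma_d+o(1))j$ nodal domains, where $\gamma_d<1$ depends only on $d$. The same holds, with a constant depending on the structure, on every closed real analytic sub-Riemannian manifold of dimension $d\ge 2$, whatever its singularities. The proof uses neither the Faber--Krahn inequality nor the value of the constant in Weyl's law.
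\\
\\
Mathematics Subject Classification (2020): 53C17, 58J50, 35P20, 35H20.
\\
Keywords: sub-Riemannian geometry, nodal domain, Pleijel's theorem, Weyl's law, Carnot group, spectral minimal partition.
\end{abstract}

\section{Introduction and main result}

Montgomery's book \cite{mo} put the spectral geometry of sub-Laplacians among the basic problems of sub-Riemannian geometry. In the equiregular case much is now known about eigenvalues. M\'etivier \cite{me} found the leading term of the counting function, and Inahama and Taniguchi \cite{it} expanded the heat trace to all orders. The latter authors also stress that the leading constant is hard to compute outside a few examples. This difficulty has obstructed one of the oldest questions about eigenfunctions.

By Courant's theorem, the $j$th eigenfunction of the Laplacian has at most $j$ nodal domains. On an interval the bound is attained for every $j$. Pleijel \cite{pl} showed that for plane domains the number is eventually at most $\gamma j$ with $\gamma<1$, and B\'erard and Meyer \cite{bm} proved this on Riemannian manifolds of dimension at least two. These proofs compare two explicit numbers, the Faber--Krahn constant and the Weyl constant. For a sub-Laplacian neither number is known in general. In this paper we prove Pleijel's theorem by an argument that needs neither.

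We first fix the setting. A sub-Riemannian structure on a connected smooth manifold $M$ of dimension $d$ is given locally by smooth vector fields $X_1,\dots,X_n$ whose iterated brackets span every tangent space. We write $\nabla f=(X_1f,\dots,X_nf)$. Local families define the same structure if they give the same $|\nabla f|^2$. Let $\mathcal D_i(x)$ be the span at $x$ of the brackets of length at most $i$, with $\mathcal D_0=0$. The structure is \emph{equiregular} if every $\dim\mathcal D_i(x)$ is independent of $x$. In that case we take the $X_i$ to be a local orthonormal frame, so that $n\le d$, and
$\nu=\sum_i i(\dim\mathcal D_i-\dim\mathcal D_{i-1})$
is the Hausdorff dimension.

Let $\mu$ be a measure with smooth positive density, for instance Popp's measure, and let $\Delta=\sum_i(X_i^2+({\rm div}_\mu X_i)X_i)$. For a non-empty relatively compact open set $\Omega\subset M$, let $H_\Omega$ be the Friedrichs extension of $-\Delta$ from $C_c^\infty(\Omega)$. No regularity of $\partial\Omega$ is assumed, and $\Omega=M$ is allowed when $M$ is closed. The spectrum consists of eigenvalues $\lambda_1\le\lambda_2\le\cdots$. We denote by $u_j$ any real eigenfunction for $\lambda_j$, and by $\Nod(u_j)$ the number of connected components of $\{u_j\ne0\}$.

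\begin{theorem}\label{tm.main}
For every $d\ge2$ there is a constant $\gamma_d<1$ with the following property. For every equiregular sub-Riemannian manifold of dimension $d$, and all $\mu$ and $\Omega$ as above,
\[
\limsup_{j\to\infty}\frac{\Nod(u_j)}{j}\le\gamma_d .
\]
\end{theorem}

For real analytic structures, equiregularity can be dropped.

\begin{theorem}\label{tm.main2}
Let $M$ be a closed real analytic manifold of dimension $d\ge2$. Let the structure be defined by real analytic vector fields $X_1,\dots,X_n$ on $M$, let $\mu$ have a real analytic density, and let $\Omega=M$. Then
\[
\limsup_{j\to\infty}\frac{\Nod(u_j)}{j}<1 .
\]
\end{theorem}

Both results follow from Theorems \ref{tm.equi} and \ref{tm.ana}, which concern arbitrary functions with disjoint supports. They therefore also apply to spectral minimal partitions in the sense of \cite{hht}. Let $\mathfrak L_j$ be the infimum of $\max_i\lambda_1(H_{D_i})$ over all families of $j$ disjoint non-empty open sets $D_i\subset\Omega$.

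\begin{corollary}\label{cor.part}
In the setting of either theorem, only finitely many $j$ admit an eigenfunction with $\Nod(u_j)\ge j$. Moreover, $\liminf_{j\to\infty}\mathfrak L_j/\lambda_j>1$.
\end{corollary}

Courant-type bounds for sub-Laplacians were obtained by Eswarathasan and Letrouit \cite{el}. The study of Pleijel's theorem in this setting was begun by Frank and Helffer \cite{fh}. In the equiregular case they reduced it to an inequality between the Faber--Krahn and Weyl constants of the tangent groups. They verified that inequality for the products ${\mathbb H}_a\times\R^b$ of a Heisenberg group and a Euclidean space, except for ${\mathbb H}_1$, ${\mathbb H}_2$, ${\mathbb H}_3$ and ${\mathbb H}_1\times\R$. These four cases were obtained conditionally on Pansu's isoperimetric conjecture. Qiu \cite{qiu} treated most H-type groups. A class of degenerate elliptic operators is considered in \cite{fh2}, and coarse nodal counts in \cite{ss}. As far as we know, Theorem \ref{tm.main} was open for three-dimensional contact manifolds, and no result covered tangent groups of arbitrary step.

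The idea of the proof is as follows. Let $V$ be spanned by functions with disjoint supports and Rayleigh quotient at most $\lambda$. Suppose that $\dim V$ is close to the number $N(\lambda)$ of eigenvalues up to $\lambda$. By Weyl's law, $V$ contains a subspace of dimension about $\ve N(\lambda)$ that is orthogonal to the spectrum below $(1-\ve)\lambda$. Its elements are approximate eigenfunctions. Any two of them satisfy $v\nabla w=w\nabla v$. Unique continuation on the tangent group then shows that, on a ball of radius $R/\sqrt\lambda$, they are all nearly proportional to one function. However, the spectral window has about $\ve R^\nu$ states in such a ball, and a dilation argument shows that one function can account for only $O(\ve R^{\nu-1})$ of them. For large $R$ this is a contradiction.

Several ingredients have classical models. Reading $j-\Nod(u_j)$ as the index of a quadratic form goes back to \cite{bks,cjm}. Counting dimensions through a concentration operator follows Landau \cite{lan}. The dilation estimate is of Agmon--H\"ormander type \cite{ah}, and it uses the generator of dilations as in Mourre's method \cite{mou}.

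Our constants come from a compactness argument and are not explicit. We do not prove the inequality between the Faber--Krahn and Weyl constants studied in \cite{fh}, and we do not treat general smooth structures that are neither equiregular nor analytic.

The paper is arranged as follows. Section 2 collects known facts. Section 3 proves the dilation estimate on Carnot groups. Section 4 contains the blow-up arguments, and Section 5 the key inequality (Theorem \ref{tm.key}). Section 6 deduces Theorem \ref{tm.main}, and Section 7 proves Theorem \ref{tm.main2}. Section 8 gives examples.

Functions are real valued, $\|\cdot\|$ is the $L^2$ norm, and $B(x,\rho)$ is the open ball for the sub-Riemannian distance.

\section{Preliminaries from subelliptic analysis}

We write $\cE(f)=\int|\nabla f|^2d\mu$, and $H^1_0(\Omega)$ for the form domain of $H_\Omega$. The number of eigenvalues not exceeding $\lambda$ is $N_\Omega(\lambda)$. The kernel of $e^{-tH_\Omega}$ is $p^\Omega_t(x,y)$, and it increases with $\Omega$.

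\medskip
{\bf (a)} \emph{Disjoint supports.} Let $P_\Omega(\lambda)$ be the largest number of non-zero functions $f_i\in H_0^1(\Omega)$ such that $f_if_{i'}=0$ a.e.\ for $i\ne i'$ and $\cE(f_i)\le\lambda\|f_i\|^2$. Since $\nabla f=0$ a.e.\ on $\{f=0\}$, any $v,w$ in the span of such a family satisfy
\begin{equation}\label{eq.V}
\cE(v)\le\lambda\|v\|^2,\qquad v\nabla w=w\nabla v\quad\text{a.e.}
\end{equation}
In particular $P_\Omega\le N_\Omega$. We also have (see \cite{el,fh})
\begin{equation}\label{eq.nod}
\Nod(u_j)\le P_\Omega(\lambda_j).
\end{equation}
Indeed, let $D$ be a nodal domain, say with $u_j>0$ on $D$. As $u_j$ is smooth in $\Omega$, the function $f=u_j\one_D$ is locally Lipschitz and $\nabla f=\one_D\nabla u_j$. If $\varphi_k\in C_c^\infty(\Omega)$ tends to $u_j$ in $H^1_0(\Omega)$, then $\min(f,\varphi_k^+)$ is bounded in $H^1_0(\Omega)$ and tends to $f$ in $L^2$. Thus $f\in H_0^1(\Omega)$. Testing the eigenvalue equation with $f$ gives $\cE(f)=\lambda_j\|f\|^2$.

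\medskip
{\bf (b)} \emph{Weyl's law.} Let $M$ be equiregular. There is a continuous function $c_0>0$ on $M$ such that, for every $\Omega$, $t^{\nu/2}p_t^\Omega(x,x)\to c_0(x)$ locally uniformly in $\Omega$ as $t\searrow0$ \cite{me,it,cht1}. Comparison with a larger open set gives $p^\Omega_t(x,x)\le C_\Omega t^{-\nu/2}$ for $x\in\Omega$ and $t\le1$. By dominated convergence and Karamata's theorem,
\begin{equation}\label{eq.weyl}
N_\Omega(\lambda)\sim W\lambda^{\nu/2},\qquad
W=\frac1{\Gamma(1+\nu/2)}\int_\Omega c_0\,d\mu>0 .
\end{equation}

\medskip
{\bf (c)} \emph{Convergence to a Carnot group.} A Carnot group $G$ is always given together with left-invariant fields $Y_1,\dots,Y_n$ spanning its first layer. We write $0$ for the identity, $dg$ for a Haar measure, $\delta_a$ for the dilations, $|g|=\dist(0,g)$ and $B_R=\{|g|<R\}$. The volume of $B_R$ is proportional to $R^\nu$. The operator $L=-\sum Y_i^2$ is essentially self-adjoint on $C_c^\infty(G)$.

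Let $\Omega_k$ be relatively compact open subsets of sub-Riemannian manifolds with smooth measures $\mu_k$. Let $x_k\in\Omega_k$ and $r_k>0$. We say that $(\Omega_k,x_k,r_k)$ \emph{converges to $G$} if there are smooth open embeddings $\Theta_k:O_k\to\Omega_k$ such that:
\begin{itemize}
\item each compact subset of $G$ lies in the open set $O_k\subset G$ for large $k$, and $\Theta_k(0)=x_k$;
\item $Y_i^k:=r_k\Theta_k^*X_i^k\to Y_i$ in $C^\infty_{\rm loc}(G)$, for some fields $X_1^k,\dots,X_n^k$ that define the structure on $\Theta_k(O_k)$;
\item $\Theta_k^*\mu_k=w_k\rho_k\,dg$, with constants $w_k>0$ and $\rho_k\to1$ in $C^\infty_{\rm loc}(G)$.
\end{itemize}
We pull functions back by $\tilde f=w_k^{1/2}f\circ\Theta_k$. Then $\int\tilde f^2\rho_k\,dg=\int_{\Theta_k(O_k)} f^2d\mu_k$, and $Y_i^k\tilde f$ is the pull-back of $r_kX^k_if$.

If $M$ is equiregular, $x_k\to x\in\Omega$ and $r_k\to0$, then $(\Omega,x_k,r_k)$ converges to the tangent group at $x$. This is the nilpotent approximation, which is locally uniform in the equiregular case \cite{me,bel}.

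\medskip
{\bf (d)} \emph{Stability.} Suppose that $(\Omega_k,x_k,r_k)$ converges to $G$. We use three standard consequences.

(d1) We have $r_k^{-1}\dist(\Theta_kg,\Theta_kh)\to\dist(g,h)$ locally uniformly. If $R<R'$, then $B(x_k,Rr_k)\subset\Theta_k(B_{R'})$ for large $k$. This is the continuity of the distance with respect to the vector fields \cite[Chapter 3]{abb}.

(d2) H\"ormander's estimates \cite{ho} are uniform over $C^\infty$-bounded families of systems whose brackets of bounded length span uniformly; see \cite{cht1}. Hence, if $f_k$ and $Y_i^kf_k$ are bounded in $L^2(U)$ for a bounded open set $U\subset G$, a subsequence of $f_k$ converges in $L^2_{\rm loc}(U)$. The limit $f$ satisfies $Y_i^kf_k\to Y_if$ weakly.

(d3) For each $t>0$, $w_k\,p^{\Omega_k}_{tr_k^2}(x_k,x_k)\to t^{-\nu/2}p_1^G(0,0)$. Indeed, the rescaled diffusions converge in law. Their densities solve uniformly hypoelliptic equations and so converge locally uniformly \cite{cht1}.

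\medskip
{\bf (e)} \emph{Unique continuation.} Let $U$ be a connected open subset of a Carnot group. A distributional solution of $Lu=u$ in $U$ is smooth \cite{ho}. If it vanishes on a non-empty open subset, it vanishes in $U$. This is Bony's theorem for H\"ormander operators with analytic coefficients \cite[Section 4]{bo}. We use it only on groups.

\section{Free nilpotent Lie group and a dilation estimate}

The next lemma says that an approximate eigenfunction can put only a small part of its mass in a ball. The free nilpotent group serves to make the constant independent of $G$.

\begin{lemma}\label{lm.AH}
Let $G$ be a Carnot group of dimension $d\ge2$. There is a constant $C_0$, depending only on $d$ and $n$, with the following property. If $R\ge1$, $0<\ve\le1$, and $u\in{\rm Dom}(L)$ satisfies $\|u\|\le1$ and $\|(L-1)u\|\le4\ve$, then
\[
\int_{B_R}u^2\,dg\le C_0\,\ve R^{\nu-1}.
\]
\end{lemma}

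\begin{proof}
Let $s\le d$ be the step. Constants $C$ depend only on $n$ and $s$. Fix $f\in L^2(G)$ vanishing outside $B_R$, with $\|f\|=1$, and put $h=e^{-L}f$. Let $Eh=\frac{d}{da}\big|_{a=1}h\circ\delta_a$. We first show that
\begin{equation}\label{eq.E}
\|Eh\|\le CR^s .
\end{equation}

Let $F$ be the free Carnot group of step $s$ on $n$ generators, and let $\pi:F\to G$ send the generators to the $Y_i$. This homomorphism commutes with dilations and satisfies $|\pi z|\le|z|$. Lifting a minimizing curve shows that each $g\in G$ has a preimage $z$ with $|z|=|g|$. For a word $I=(i_1,\dots,i_l)$ write $Y^I=Y_{i_1}\cdots Y_{i_l}$ and $|I|=l$. On $F$, the generator of dilations is a combination of such products with $1\le|I|\le s$, whose coefficients are homogeneous polynomials of degree $|I|$. Evaluating at $z$, we get
\[
|Eh(g)|\le C\sum_{1\le|I|\le s}|g|^{|I|}\,|Y^Ih(g)| .
\]
The heat kernel $q$ of $F$ at time one is a Schwartz function \cite[Chapter 1]{fs}, and $h(g)=\int_Ff(g\pi(z))q(z)dz$. Hence $Y^Ih(g)=\int_Ff(g\pi(z))q_I(z)dz$ with Schwartz functions $q_I$ that depend only on $F$. If $f(g\pi(z))\ne0$, then $|g|\le R+|z|$. Minkowski's inequality gives
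\[
\big\||g|^{|I|}Y^Ih\big\|\le\int_F(R+|z|)^{|I|}|q_I(z)|\,dz\le CR^s,
\]
which proves \eqref{eq.E}.

The operators $U_ah=a^{\nu/2}h\circ\delta_a$ are unitary and satisfy $LU_a=a^2U_aL$. By \eqref{eq.E},
\[
\|U_ah-h\|\le|\log a|\,\|(E+\nu/2)h\|\le CR^s|\log a| .
\]
Put $m(b)=\|\one_{[0,b]}(L)h\|^2$. Then $m(b/a^2)=\|\one_{[0,b]}(L)U_ah\|^2$, so that
$|m(b)-m(b/a^2)|\le CR^s|\log a|$.
If $\sigma_f$ is the spectral measure of $f$, then $dm=e^{-2b}d\sigma_f$. Thus $\sigma_f$ has density at most $CR^s$ on $[1/2,2]$. By the Cauchy--Schwarz inequality,
\[
\la u,f\ra^2\le\big(\|(L-1)u\|^2+\ve^2\|u\|^2\big)\int\frac{d\sigma_f(b)}{(b-1)^2+\ve^2}
\le17\ve^2\Big(\frac{CR^s}{\ve}+4\Big).
\]
We take the supremum over $f$. It remains to note that $s\le\nu-1$. Indeed, $\nu=d\ge2$ if $s=1$, and $\nu\ge s+2$ if $s\ge2$.
\end{proof}

\section{Blow-up limits}

In this section and the next we fix $d\ge2$, $n$ and $\nu$. All Carnot groups have dimension $d$ and Hausdorff dimension $\nu$.

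\begin{definition}
A sequence $(\Omega_k,K_k,r_k)$, with Borel sets $K_k\subset\Omega_k$, is \emph{admissible} if, for every choice of points $x_k\in K_k$ along any subsequence, a further subsequence of $(\Omega_k,x_k,r_k)$ converges to a Carnot group.
\end{definition}

For an admissible sequence we often omit the index $k$. We use the notation
\[
A=r^2H_\Omega,\qquad Z=(A-1)(A+1)^{-1},\qquad
\cQ_U(v)=\int_U\big(v^2+r^2|\nabla v|^2\big)d\mu .
\]
The operator $Z$ preserves $H_0^1(\Omega)$. For $v,\varphi\in H_0^1(\Omega)$, the spectral theorem gives
\begin{equation}\label{eq.Z}
\int\big(r^2\nabla v\cdot\nabla\varphi-v\varphi\big)d\mu
=\int\big(r^2\nabla (Zv)\cdot\nabla\varphi+(Zv)\varphi\big)d\mu .
\end{equation}
Thus $\cQ_U(Zv)$ measures how far $v$ is from solving $-r^2\Delta v=v$ in $U$.

In the lemmas below, the meaning of ``large $k$'' may depend on the sequence and on all parameters. The constants do not depend on the sequence.

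\begin{lemma}\label{lm.cover}
Let $R\ge R_0:=2^{\nu+4}$. For an admissible sequence and large $k$, every $Rr$-separated set $\{x_\alpha\}\subset K$ has the following properties.
\begin{itemize}
\item[(i)] The balls $B(x_\alpha,3Rr)$ lie in $\Omega$, and no point is in more than $13^\nu$ of them.
\item[(ii)] The number of points $x_\alpha$ is at most $(R_0/R)^\nu N_\Omega(r^{-2})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The inclusion follows from (d1). Suppose that $13^\nu+1$ of the balls meet, for infinitely many $k$. Blow up at one of their centers. By (d1) we obtain $13^\nu+1$ points of $\overline{B_{6R}}\subset G$ at mutual distance at least $R$. The balls of radius $R/2$ about them are disjoint and lie in $B_{13R/2}$. This is impossible by comparison of volumes.

(ii) Put $\rho=2^{\nu+1}=R_0/8$. On any $G$, the function $(\rho-|g|)^+$ has Rayleigh quotient at most $2^{\nu+2}\rho^{-2}<1$. So some $\varphi\in C_c^\infty(B_\rho)$ has Rayleigh quotient less than $1$. A maximal $2\rho$-separated subset of $B_{R/4}$ has at least $(R/R_0)^\nu$ points. The corresponding left translates of $\varphi$ have disjoint supports in $B_{3R/8}$.

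We transfer these functions by $\Theta_k$. By admissibility, for large $k$ and every $x\in K$, the ball $B(x,Rr/2)$ carries at least $(R/R_0)^\nu$ disjointly supported functions of Rayleigh quotient at most $r^{-2}$. The balls $B(x_\alpha,Rr/2)$ are disjoint, and $P_\Omega\le N_\Omega$. This proves (ii).
\end{proof}

\begin{lemma}\label{lm.window}
Let $R\ge1$, $0<\ve\le1$ and $C_1=2^\nu C_0$. For an admissible sequence and large $k$, every $x\in K$ and every $u\in{\rm Dom}(A)$ with $\|u\|\le1$ and $\|(A-1)u\|\le4\ve$ satisfy
\[
\int_{B(x,Rr)}u^2d\mu\le C_1\ve R^{\nu-1}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $x_k,u_k$ along a subsequence, and we may assume that $(\Omega_k,x_k,r_k)$ converges to some $G$. We have $r_k^2\cE(u_k)\le5$. By (d2), we may assume that $\tilde u_k\to u$ in $L^2_{\rm loc}(G)$, and that the pull-backs of $(A-1)u_k$ converge weakly in $L^2_{\rm loc}(G)$ to some $f$. Then $\|u\|\le1$, $\|f\|\le4\ve$, and $(L-1)u=f$ in the sense of distributions. By essential self-adjointness, $u\in{\rm Dom}(L)$. Now (d1) and Lemma \ref{lm.AH} give
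\[
\limsup_k\int_{B(x_k,Rr_k)}u_k^2\,d\mu_k\le\int_{B_{2R}}u^2dg\le\tfrac12C_1\ve R^{\nu-1},
\]
a contradiction.
\end{proof}

The next lemma is what makes the constant in Theorem \ref{tm.main} universal.

\begin{lemma}\label{lm.diag}
Suppose that for each $j\ge1$ we are given a sequence converging to a Carnot group $G_j$. Then we can select one term from each of infinitely many of these sequences so that the selected terms converge to a Carnot group.
\end{lemma}

\begin{proof}
We may assume that the dimensions of the layers of $G_j$ do not depend on $j$. In the $l$th layer, choose among the brackets of $Y_1,\dots,Y_n$ of length $l$ a basis whose determinant has the largest absolute value. By Cramer's rule, all brackets of length $l$ have coordinates in $[-1,1]$ in this basis. By the Jacobi identity, the structure constants are then bounded.

Pass to a subsequence for which the bases are given by the same words and all these coordinates converge. The limit is a graded Lie algebra. Its basis vectors are still brackets of the generators, so it is stratified and defines a Carnot group $G$. Identify all the groups with $\R^d$ by exponential coordinates. The Baker--Campbell--Hausdorff formula shows that the fields $Y_i$ of $G_j$ converge to those of $G$ in $C^\infty_{\rm loc}$, and Lebesgue measure is a Haar measure for all of them. From the $j$th sequence select a term whose fields and density are within $1/j$ of their limits, in the $C^j$ norm on the Euclidean ball of radius $j$.
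\end{proof}

We now show that approximate solutions satisfying the second relation in \eqref{eq.V} are locally almost proportional.

\begin{lemma}\label{lm.rank}
For $R\ge1$ and $\eta>0$ there is a constant $\Lambda$ such that the following holds for every admissible sequence and large $k$. Let $x\in K$, $B=B(x,Rr)$ and $B^*=B(x,3Rr)$. Let $S\subset H_0^1(\Omega)$ be a two-dimensional space such that $v\nabla w=w\nabla v$ a.e.\ for all $v,w\in S$. Then some non-zero $v\in S$ satisfies
\[
\int_Bv^2d\mu\le\eta\,\cQ_{B^*}(v)+\Lambda\,\cQ_{B^*}(Zv).
\]
\end{lemma}

\begin{proof}
Suppose that no $\Lambda$ works. For each integer $\Lambda$ there is then a sequence of counterexamples converging to a Carnot group. By Lemma \ref{lm.diag}, we obtain one sequence $(\Omega_k,x_k,r_k)$ converging to a Carnot group $G$, numbers $\Lambda_k\to\infty$, and spaces $S_k$ such that
\begin{equation}\label{eq.contra}
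\int_Bv^2d\mu_k>\eta\,\cQ_{B^*}(v)+\Lambda_k\cQ_{B^*}(Zv)\qquad(0\ne v\in S_k).
\end{equation}
In particular, $S_k$ has a basis $v_k,v_k'$ that is orthonormal in $L^2(B)$. On these two functions $\cQ_{B^*}$ is at most $1/\eta$, while $\cQ_{B^*}(Z\,\cdot)$ tends to zero.

By (d1), $\Theta_k(B_{2R})\subset B^*$ and $B\subset\Theta_k(B_{3R/2})$ for large $k$. By (d2), we may assume that $\tilde v_k\to v$ and $\tilde v'_k\to v'$ in $L^2_{\rm loc}(B_{2R})$, with weak convergence of the horizontal derivatives. Orthonormality gives
\[
\int_{B_{3R/2}}(av+bv')^2dg\ge a^2+b^2\qquad(a,b\in\R).
\]
So $v$ and $v'$ are linearly independent.

Passing to the limit in \eqref{eq.Z}, we find $Lv=v$ and $Lv'=v'$ in $B_{2R}$. Hence $v$ and $v'$ are smooth. In the identity $\tilde v_kY_i^k\tilde v_k'=\tilde v_k'Y_i^k\tilde v_k$, each side is the product of a strongly and a weakly convergent sequence. Therefore $vY_iv'=v'Y_iv$.

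On a small ball where $v\ne0$, the quotient $v'/v$ is annihilated by every $Y_i$, so it equals a constant $c$. By {\bf (e)}, $v'=cv$ in the connected set $B_{2R}$. This contradicts linear independence.
\end{proof}

\section{Counting functions with disjoint supports}

The following inequality is the key to both main theorems.

\begin{theorem}\label{tm.key}
There is $\ve\in(0,1/4]$, depending only on $d$, $n$ and $\nu$, such that for every admissible sequence and large $k$, with $\lambda=r^{-2}$,
\[
P_\Omega(\lambda)\le N_\Omega\big((1-\ve)\lambda\big)+\frac\ve2N_\Omega(\lambda)
+60\int_{\Omega\setminus K}p^\Omega_{1/\lambda}(x,x)\,d\mu(x).
\]
\end{theorem}

\begin{proof}
We choose the constants in the order
\[
R=\max(R_0,16C_1R_0^\nu),\qquad \eta=\frac{13^{-\nu}}{64},\qquad
\ve=\min\Big(\frac14,\frac\eta\Lambda\Big),
\]
where $\Lambda$ is given by Lemma \ref{lm.rank} for these $R$ and $\eta$. Take $k$ so large that Lemmas \ref{lm.cover}, \ref{lm.window} and \ref{lm.rank} apply. Write $N=N_\Omega(\lambda)$.

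\smallskip
\emph{Step 1: a space of approximate eigenfunctions.}
Let $V$ be the span of $P_\Omega(\lambda)$ functions as in {\bf (a)}. Let $V'\subset V$ consist of the elements orthogonal to all eigenfunctions with eigenvalue at most $(1-\ve)\lambda$. Then
\begin{equation}\label{eq.ell}
\ell:=\dim V'\ge P_\Omega(\lambda)-N_\Omega\big((1-\ve)\lambda\big).
\end{equation}
We may assume that $\ell\ge1$. Let $v\in V'$ have norm one. Its spectral measure $\sigma$ for $A$ is a probability measure on $(1-\ve,\infty)$, with mean at most $1$ by \eqref{eq.V}. Hence
\[
\int(b-1)^+d\sigma(b)\le\int(1-b)^+d\sigma(b)\le\ve .
\]
Put $\Pi=\one_{[1-\ve,1+4\ve]}(A)$. It follows that
\begin{equation}\label{eq.three}
\la v,\Pi v\ra\ge\frac34,\qquad \cQ_\Omega(v)\le2,\qquad
\cQ_\Omega(Zv)=\int\frac{(b-1)^2}{b+1}\,d\sigma(b)\le2\ve .
\end{equation}

\smallskip
\emph{Step 2: a basis adapted to each ball.}
Let $\{x_\alpha\}_{\alpha\ge1}$ be a maximal $Rr$-separated subset of $K$. Put $B_\alpha=B(x_\alpha,Rr)$ and $B_\alpha^*=B(x_\alpha,3Rr)$. Split $\bigcup B_\alpha$ into disjoint Borel sets $D_\alpha\subset B_\alpha$. The remaining set $D_0=\Omega\setminus\bigcup B_\alpha$ is disjoint from $K$.

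By Lemma \ref{lm.rank} and \eqref{eq.V}, the quadratic form
\[
\beta_\alpha(v)=\eta\,\cQ_{B_\alpha^*}(v)+\Lambda\,\cQ_{B_\alpha^*}(Zv)-\int_{B_\alpha}v^2d\mu
\]
has at most one negative eigenvalue on $V'$. So $V'$ has a basis $v_1^\alpha,\dots,v_\ell^\alpha$, orthonormal in $L^2(\Omega)$, with $\beta_\alpha(v_i^\alpha)\ge0$ for $i\ge2$. Let $v_1^0,\dots,v_\ell^0$ be any orthonormal basis.

The trace of a bilinear form on $V'$ does not depend on the orthonormal basis. We use this repeatedly. First, it gives
\begin{equation}\label{eq.mass}
\sum_{\alpha\ge0}\sum_{i=1}^\ell\int_{D_\alpha}(v_i^\alpha)^2d\mu=\ell,\qquad
\sum_{\alpha\ge0}\sum_{i=1}^\ell\int_{D_\alpha}(\Pi v_i^\alpha)^2d\mu\le\ell .
\end{equation}
Next, together with \eqref{eq.three} and Lemma \ref{lm.cover}(i), it gives
\begin{equation}\label{eq.rest}
\begin{split}
\sum_{\alpha\ge1}\sum_{i\ge2}\int_{B_\alpha}(v_i^\alpha)^2d\mu
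&\le\sum_{\alpha\ge1}\sum_{i=1}^\ell\big(\eta\,\cQ_{B_\alpha^*}(v_i^0)+\Lambda\,\cQ_{B_\alpha^*}(Zv_i^0)\big)\\
&\le13^\nu(2\eta+2\Lambda\ve)\,\ell\le\frac\ell{16}.
\end{split}
\end{equation}

\smallskip
\emph{Step 3: the trace of $\Pi$ on $V'$.}
By \eqref{eq.three},
\begin{equation}\label{eq.trace}
\frac34\,\ell\le\sum_{\alpha\ge0}\sum_{i=1}^\ell\int_{D_\alpha}v_i^\alpha\,\Pi v_i^\alpha\,d\mu .
\end{equation}
We split this sum into three parts and apply the Cauchy--Schwarz inequality to each.

The terms with $\alpha\ge1$ and $i\ge2$ contribute at most $\ell/4$, by \eqref{eq.mass} and \eqref{eq.rest}.

For the terms with $\alpha\ge1$ and $i=1$, note that $\|(A-1)\Pi v_1^\alpha\|\le4\ve$. Lemmas \ref{lm.window} and \ref{lm.cover}(ii) give
\[
\sum_{\alpha\ge1}\int_{B_\alpha}(\Pi v_1^\alpha)^2d\mu
\le\Big(\frac{R_0}R\Big)^\nu N\,C_1\ve R^{\nu-1}\le\frac{\ve N}{16}.
\]
By \eqref{eq.mass}, these terms contribute at most $\frac14\sqrt{\ell\ve N}$.

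For the terms with $\alpha=0$, let $\Pi(x,y)$ be the kernel of $\Pi$. Bessel's inequality and $1+4\ve\le2$ give
\[
\sum_i(\Pi v_i^0(x))^2\le\Pi(x,x)\le e^2p_{1/\lambda}^\Omega(x,x).
\]
So these terms contribute at most $\sqrt{\ell\tau}$, where $\tau=e^2\int_{\Omega\setminus K}p_{1/\lambda}^\Omega(x,x)d\mu$.

Thus \eqref{eq.trace} yields $\sqrt\ell\le\frac12\sqrt{\ve N}+2\sqrt\tau$, and hence $\ell\le\ve N/2+8\tau$. Since $8e^2<60$, the theorem follows from \eqref{eq.ell}.
\end{proof}

\section{On equiregular sub-Riemannian manifolds}

\begin{theorem}\label{tm.equi}
For each $d\ge2$ there is $\gamma_d<1$ such that, in the setting of Theorem \ref{tm.main},
\[
\limsup_{\lambda\to\infty}\frac{P_\Omega(\lambda)}{N_\Omega(\lambda)}\le\gamma_d .
\]
\end{theorem}

\begin{proof}
Let $K\subset\Omega$ be compact and let $r_k\to0$. By {\bf (c)}, the sequence $(\Omega,K,r_k)$ is admissible. Theorem \ref{tm.key} and {\bf (b)} give
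\[
\limsup_{\lambda\to\infty}\frac{P_\Omega(\lambda)}{N_\Omega(\lambda)}
\le(1-\ve)^{\nu/2}+\frac\ve2+\frac{60\,C_\Omega}{W}\,\mu(\Omega\setminus K).
\]
The number $\ve$ does not depend on $K$, so we may let $K$ exhaust $\Omega$. Since $\nu\ge2$, the upper limit is at most $1-\ve/2$. For a given $d$ there are only finitely many possible pairs $(n,\nu)$. We let $\gamma_d$ be the largest of the corresponding numbers $1-\ve/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.main}]
For each $\theta\in(0,1)$ and large $j$ we have $N_\Omega(\theta\lambda_j)<j\le N_\Omega(\lambda_j)$. Hence $N_\Omega(\lambda_j)\sim j$ by \eqref{eq.weyl}. Now use \eqref{eq.nod} and Theorem \ref{tm.equi}.
\end{proof}

\section{On real analytic sub-Riemannian manifolds}

In this section $M$, $X_1,\dots,X_n$ and $\mu$ are as in Theorem \ref{tm.main2}. We write $P=P_M$, $N=N_M$ and $p_t=p_t^M$. Constants may depend on the structure, and $\asymp$ means equality up to such constants. All radii are smaller than a fixed small number. Our goal is the following.

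\begin{theorem}\label{tm.ana}
We have $\limsup_{\lambda\to\infty}P(\lambda)/N(\lambda)<1$.
\end{theorem}

The spectrum may now be concentrated near the singular set. We show that a definite fraction of it still lies in regions that resemble Carnot groups at the scale of the wavelength. We then apply Theorem \ref{tm.key} in those regions.

Choose $s$ so that the brackets $X_I$, indexed by words with $|I|\le s$, span everywhere. For a $d$-tuple $\bI=(I_1,\dots,I_d)$ of such words, put $|\bI|=\sum|I_j|$. Let $\omega_\bI(x)$ be the $\mu$-volume of the parallelepiped spanned by $X_{I_1}(x),\dots,X_{I_d}(x)$. Set
\[
a_l(x)=\max_{|\bI|=l}\omega_\bI(x),\qquad
\mathsf v(x,\rho)=\max_{l\le ds}a_l(x)\rho^l,\qquad
\fm(\rho)=\int_M\frac{d\mu(x)}{\mathsf v(x,\rho)} .
\]
Let $\deg(x,\rho)$ be the smallest $l$ attaining the maximum in $\mathsf v(x,\rho)$. It is non-decreasing in $\rho$. We use four known results.

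\medskip
{\bf (A)} By \cite{nsw}, $\mu(B(x,\rho))\asymp\mathsf v(x,\rho)$. The set
\[
{\rm Box}(x,\rho)=\Big\{\exp\Big(\sum_{|I|\le s}\xi_IX_I\Big)x:\ |\xi_I|<\rho^{|I|}\Big\}
\]
lies between $B(x,c\rho)$ and $B(x,C\rho)$. In particular, $\mu$ is doubling. As $M$ is a length space, there is $b>0$ such that \cite{bu}
\begin{equation}\label{eq.ann}
\mu\big(B(x,\rho)\setminus B(x,(1-\theta)\rho)\big)\le C\theta^{2b}\mu(B(x,\rho))\qquad(0<\theta<1).
\end{equation}

{\bf (B)} By \cite{nsw,st}, there is $c>0$ with the following property. Suppose that $\omega_\bI(x)\rho^{|\bI|}=\mathsf v(x,\rho)$. Then $\Theta(\xi)=\exp(\sum_j\rho^{|I_j|}\xi_jX_{I_j})x$ embeds $\{|\xi|<c\}\subset\R^d$ in $M$. The fields $\rho^{|I|}\Theta^*X_I$ and the density of $\Theta^*\mu/\mathsf v(x,\rho)$ are bounded in $C^\infty$. This density, and the absolute value of the determinant of the fields $\rho^{|I_j|}\Theta^*X_{I_j}$, are bounded away from zero. All bounds are uniform in $x$ and $\rho$. In particular, $\omega_\bI\asymp\omega_\bI(x)$ on a ball $B(x,c'\rho)$.

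{\bf (C)} By \cite{js}, $p_{\rho^2}(x,x)\asymp1/\mathsf v(x,\rho)$. Hence $N(\rho^{-2})\le C\fm(\rho)$.

{\bf (D)} By Colin de Verdi\`ere, Hillairet and Tr\'elat \cite[Theorem II.2]{cht2}, $N(\lambda)\sim C\lambda^\gamma(\log\lambda)^l$ for some $C,\gamma>0$ and some integer $l\ge0$.

\medskip
We call $(x,r)$ \emph{$T$-good of degree $\nu$} if $\deg(y,\rho)=\nu$ for all $y\in B(x,Tr)$ and $\rho\in[r/T,Tr]$. If $(x,r)$ is $2T$-good, then $(y,r)$ is $T$-good for every $y\in B(x,Tr)$.

\begin{lemma}\label{lm.carnot}
Let $(x_k,r_k)$ be $T_k$-good of degree $\nu$, with $T_k\to\infty$. Then a subsequence of $(M,x_k,r_k)$ converges to a Carnot group of Hausdorff dimension $\nu$.
\end{lemma}

\begin{proof}
Note that $r_k\to0$. Passing to a subsequence, fix $\bI$ with $|\bI|=\nu$ and $\omega_\bI(x_k)=a_\nu(x_k)$. Put $\Theta_k(\xi)=\exp(\sum_jr_k^{|I_j|}\xi_jX_{I_j})x_k$. For each $t\ge1$ and large $k$, {\bf (B)} applies to $\bI$ with $\rho=tr_k$. So $\Theta_k$ embeds any given bounded open subset of $\R^d$ when $k$ is large. Along a subsequence, $r_k\Theta_k^*X_i\to Y_i$, and the density of $\Theta_k^*\mu/\mathsf v(x_k,r_k)$ tends to a positive function $\varrho$, both in $C^\infty_{\rm loc}(\R^d)$. The brackets $Y_{I_1},\dots,Y_{I_d}$ of the limit fields form a frame.

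On $M$, a bracket of length greater than $s$ is a combination of shorter ones with smooth coefficients. Hence $Y_J=0$ for $|J|>s$. By goodness, $a_l(y)r_k^l\le\mathsf v(y,r_k)/T_k$ for $l\ne\nu$ and $y\in B(x_k,T_kr_k)$. Hence every determinant $\det(Y_{J_1},\dots,Y_{J_d})$ with $\sum|J_j|\ne\nu$ vanishes identically. By Cramer's rule,
\[
Y_J=\sum_{j:\,|I_j|=|J|}c_J^j\,Y_{I_j}
\]
with smooth coefficients. Take the bracket with $Y_i$ and compare the components along the $Y_{I_j}$ with $|I_j|=|J|$. This gives $Y_ic_J^j=0$, so the $c_J^j$ are constant.

The $Y_{I_j}$ are therefore a basis of a stratified Lie algebra of homogeneous dimension $\nu$. The identity $\sum\xi_jY_{I_j}=\sum\xi_j\partial_j$ is inherited from the definition of $\Theta_k$. So the $Y_i$ are the left-invariant fields of the corresponding group in exponential coordinates. Finally, the divergence of $Y_i$ for $\varrho\,d\xi$ is $\lim r_k({\rm div}_\mu X_i)\circ\Theta_k=0$. Since $Y_i$ also preserves Lebesgue measure, $\varrho$ is constant.
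\end{proof}

Good points are not too rare. Apart from {\bf (D)}, the next lemma is the only place where analyticity of the structure is used.

\begin{lemma}\label{lm.many}
There is $a>0$ such that the following holds for each large $T$ and all sufficiently small $r$. There are at least $T^{-a}N(r^{-2})$ disjoint balls $B(y,Tr)$ for which $(y,r)$ is $2T$-good.
\end{lemma}

\begin{proof}
Let $\fm_T(r)$ be the integral of $1/\mathsf v(x,r)$ over the points $x$ for which $(x,r)$ is $T$-good.

\emph{Step 1.} There is $c_1\in(0,1/4]$ such that
\[
\deg(y,\rho')\le\deg(x,\rho)\qquad\text{for }y\in B(x,c_1\rho),\ \rho'\le c_1\rho .
\]
Indeed, let $l=\deg(x,\rho)$. By {\bf (A)} and {\bf (B)}, $a_l(y)\rho^l\ge c\,\mathsf v(y,\rho)$ for $y\in B(x,c'\rho)$. So at scales $\rho'\le c\rho$, no term of degree greater than $l$ exceeds the term of degree $l$.

Consequently, either $(x,c_1\rho/T)$ is $T$-good, or $\deg(y,c_1\rho/T^2)<\deg(x,\rho)$ for some $y\in B(x,c_1\rho)$. In the second case we repeat the argument from $(y,c_1\rho/T^2)$. The degree can drop at most $ds$ times.

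We apply this with $2T$ in place of $T$, where $T\ge2$. Every ball $B(x,\rho)$ then contains a ball $B(y,r)$ such that $(y,r)$ is $2T$-good. Here $r$ is one of $ds+1$ radii that depend only on $\rho$ and $T$, and $r\ge T^{-a_0}\rho$ for a constant $a_0$.

There are at least $c\,\fm(\rho)$ disjoint balls of radius $\rho$, and a fixed proportion of them give the same $r$. Each corresponding ball $B(y,r)$ contributes at least $c$ to $\fm_T(r)$. Since $\fm(r)\le(\rho/r)^{ds}\fm(\rho)$, letting $\rho\to0$ gives
\begin{equation}\label{eq.limsup}
\limsup_{r\to0}\frac{\fm_T(r)}{\fm(r)}\ge cT^{-a_1},\qquad a_1=a_0ds .
\end{equation}

\emph{Step 2.} Define $\fm_T'$ like $\fm_T$, using ${\rm Box}(x,Tr)$ instead of $B(x,Tr)$ in the definition of goodness. By {\bf (A)}, $\fm_{CT}\le\fm_T'\le\fm_{T/C}$.

For fixed $T$, the new set of good pairs $(x,r)$ and the function $\mathsf v$ are globally subanalytic. By \cite{clr,cm}, the integrals $\fm_T'(r)$ and $\fm(r)$ are polynomials in globally subanalytic functions of $r$ and their logarithms. So their quotient is definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{dmm}, and it has a limit as $r\to0$. It follows that \eqref{eq.limsup} holds with $\liminf$ in place of $\limsup$, after decreasing $c$.

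\emph{Step 3.} Take a maximal $2Tr$-separated set of points $y$ for which $(y,r)$ is $2T$-good. The balls $B(y,2Tr)$ cover all such points, and each contributes at most $CT^{ds}$ to $\fm_{2T}(r)$. By Step 2 and {\bf (C)}, there are at least $cT^{-a_1-ds}N(r^{-2})$ of them.
\end{proof}

If $(y,r)$ is $2T$-good of degree $\nu$, we write
\[
U=B(y,Tr),\qquad U'=B\big(y,(T-\sqrt T)r\big).
\]
Goodness and doubling give
\begin{equation}\label{eq.unif}
\mathsf v(x,r)=T^{-\nu}\mathsf v(x,Tr)\asymp T^{-\nu}\mu(U)\qquad(x\in U).
\end{equation}

\begin{lemma}\label{lm.local}
There is $c_2>0$ such that, for all large $T$ and all $2T$-good pairs $(y,r)$ of degree $\nu$,
\[
P_U\big((1+3/T)r^{-2}\big)\le N_{U'}(r^{-2})-c_2T^\nu .
\]
\end{lemma}

\begin{proof}
There are finitely many possible degrees. So it suffices to consider a sequence of pairs of the same degree, with $T_k\to\infty$, and to prove the inequality for large $k$ with some positive constant. Put $K_k=B(y_k,(T_k-2\sqrt{T_k})r_k)$. By Lemma \ref{lm.carnot} and (d1), the sequence $(O_k,K_k,r_k)$ is admissible for $O_k=U_k$, $U_k'$ or $M$. It remains admissible if $r_k$ is replaced by $r_k(1+3/T_k)^{-1/2}$.

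Let $W_k=\int_{U_k}p_{r_k^2}(x,x)d\mu$. By {\bf (C)}, \eqref{eq.unif} and \eqref{eq.ann}, $W_k\asymp T_k^\nu$, and for each fixed $t>0$
\begin{equation}\label{eq.shell}
\int_{U_k\setminus K_k}p_{tr_k^2}(x,x)\,d\mu=o(W_k).
\end{equation}
By (d3), $p^{O_k}_{tr_k^2}(x,x)/p_{r_k^2}(x,x)\to t^{-\nu/2}$ uniformly on $K_k$. So for $O_k=U_k$ or $U_k'$,
\[
W_k^{-1}\,{\rm Tr}\,\exp(-tr_k^2H_{O_k})\to t^{-\nu/2}\qquad(t>0).
\]
The continuity theorem for Laplace transforms gives
\[
W_k^{-1}N_{O_k}(\theta r_k^{-2})\to\theta^{\nu/2}/\Gamma(1+\nu/2),
\]
locally uniformly in $\theta>0$. Theorem \ref{tm.key} and \eqref{eq.shell} now show that
\[
P_{U_k}\big((1+3/T_k)r_k^{-2}\big)\le\big(1-\ve/2+o(1)\big)N_{U_k'}(r_k^{-2}).
\]
Since $N_{U_k'}(r_k^{-2})\asymp T_k^\nu$, the lemma follows.
\end{proof}

Cutting out the good balls creates an error supported in thin shells. The next lemma bounds its effect on the number of eigenvalues.

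\begin{lemma}\label{lm.shift}
For each $\kappa>0$ there is $C_\kappa$ with the following property. Let $0<\delta\le1$, and let $E\subset M$ be a Borel set covered by $J$ balls of radius $r$. If
\begin{equation}\label{eq.S}
r^2\cE(u)\le\|u\|^2+\frac14\int_Eu^2d\mu
\end{equation}
on a subspace $S\subset H_0^1(M)$, then $\dim S\le N((1+\delta)r^{-2})+C_\kappa\delta^{-\kappa}J$.
\end{lemma}

\begin{proof}
Let $A=r^2H_M$, and write $u=u'+u''$ with $u'=\one_{[0,2]}(A)u$. We first show that $C_\kappa\delta^{-\kappa}J$ linear conditions on $u$ suffice to ensure
\begin{equation}\label{eq.small}
\int_E(u')^2d\mu\le\delta\|u'\|^2 .
\end{equation}

By doubling, there are at most $CJ$ charts $\Theta$ as in {\bf (B)}, with $\rho=r$, whose images have bounded overlap and such that the images of $\{|\xi|<c/2\}$ cover $E$. Let $\zeta\in C_c^\infty(\{|\xi|<c\})$ equal $1$ on the smaller ball. Fix an integer $j\ge d/(2\kappa)$. Iteration of the uniform subelliptic estimate gives, for some $j'$,
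\[
\|\zeta\,(u'\circ\Theta)\|_{H^j(\R^d)}^2\le C\sum_{i\le j'}\|(A^iu')\circ\Theta\|^2_{L^2(|\xi|<c)} ,
\]
where $H^j$ is the Euclidean Sobolev space. Regard $\zeta\,(u'\circ\Theta)$ as a function on a fixed torus, and require its Fourier coefficients of frequency at most $q\ge1$ to vanish. These are $O(q^d)$ conditions for each chart. They imply that its squared $L^2$ norm is at most $Cq^{-2j}$ times its squared $H^j$ norm.

Multiply by the factor $\mathsf v(x,r)$ of each chart and sum over the charts. Since $\|A^iu'\|\le2^i\|u'\|$, we get $\int_E(u')^2d\mu\le C_jq^{-2j}\|u'\|^2$ with $C_j\ge1$. The choice $q=(C_j/\delta)^{1/(2j)}$ gives \eqref{eq.small}.

Suppose now that $u\in S$ satisfies these conditions and is orthogonal to all eigenfunctions with eigenvalue at most $(1+\delta)r^{-2}$. Then
\[
\delta\|u'\|^2+\|u''\|^2\le r^2\cE(u)-\|u\|^2\le\frac14\int_Eu^2d\mu\le\frac12\big(\delta\|u'\|^2+\|u''\|^2\big).
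\]
Hence $u=0$, which proves the bound on $\dim S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.ana}]
Let $T\ge12$ be large, and let $\lambda=r^{-2}$ be large depending on $T$. Take the disjoint balls $U_\alpha=B(y_\alpha,Tr)$, $\alpha\ge1$, given by Lemma \ref{lm.many}. Let $\nu_\alpha\ge2$ be their degrees, and put
\[
\Sigma=\sum_\alpha T^{\nu_\alpha}\ge T^{2-a}N(\lambda),\qquad
E=\bigcup_\alpha(U_\alpha\setminus U_\alpha').
\]
By \eqref{eq.unif} and \eqref{eq.ann}, $E$ can be covered by $CT^{-b}\Sigma$ balls of radius $r$.

On $U_\alpha$ define
\[
\vartheta_\alpha=\frac{\pi}{2\sqrt T}\Big(\frac{\dist(y_\alpha,\cdot)}r-T+\sqrt T\Big)^+ .
\]
Let $\chi_\alpha=\cos\vartheta_\alpha$ on $U_\alpha$ and $\chi_\alpha=0$ elsewhere. Let $\chi_0=\sin\vartheta_\alpha$ on each $U_\alpha$ and $\chi_0=1$ elsewhere. These functions are Lipschitz for the sub-Riemannian distance, $\sum_{\alpha\ge0}\chi_\alpha^2=1$, and
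\[
\Xi:=r^2\sum_{\alpha\ge0}|\nabla\chi_\alpha|^2\le\frac3T\,\one_E\quad\text{a.e.}
\]
The IMS localization formula reads
\[
r^2\cE(f)-\|f\|^2=\sum_{\alpha\ge0}\Big(r^2\cE(\chi_\alpha f)-\int(1+\Xi)(\chi_\alpha f)^2d\mu\Big).
\]

Take $P(\lambda)$ functions $f_i$ as in {\bf (a)}. For each $i$ there is an $\alpha$ such that $\chi_\alpha f_i\ne0$ and the corresponding term on the right is non-positive. Assign $i$ to one such $\alpha$. At most $P_{U_\alpha}((1+3/T)\lambda)$ indices are assigned to a given $\alpha\ge1$.

Let $P_0$ be the number of indices assigned to $0$. The corresponding functions $\chi_0f_i$ have disjoint supports and vanish on every $U_\alpha'$. Together with the eigenfunctions of all the $H_{U_\alpha'}$ with eigenvalue at most $\lambda$, they span a space on which \eqref{eq.S} holds. Lemma \ref{lm.shift} gives
\[
P_0+\sum_{\alpha\ge1}N_{U_\alpha'}(\lambda)\le N((1+\delta)\lambda)+C\,C_\kappa\delta^{-\kappa}T^{-b}\Sigma .
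\]
Choose $\delta=T^{-a}$ and $\kappa=b/(2a)$. By {\bf (D)}, for large $\lambda$,
\[
N((1+\delta)\lambda)-N(\lambda)\le C\delta N(\lambda)\le CT^{-2}\Sigma .
\]
Adding the bounds of Lemma \ref{lm.local} for all $\alpha\ge1$, we obtain
\[
P(\lambda)\le N(\lambda)-\big(c_2-CT^{-2}-CT^{-b/2}\big)\Sigma ,
\]
where $C$ does not depend on $T$. Fix $T$ so large that the bracket is at least $c_2/2$. Then $P(\lambda)\le(1-\frac12c_2T^{2-a})N(\lambda)$ for all large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.main2} and Corollary \ref{cor.part}]
By {\bf (D)}, $N(\lambda_j)\sim j$. So Theorem \ref{tm.main2} follows from \eqref{eq.nod} and Theorem \ref{tm.ana}. The first assertion of the corollary is immediate from the two main theorems.

For the second assertion, the ground states of disjoint open sets show that $j\le P_\Omega(\lambda)$ whenever $\lambda>\mathfrak L_j$. Suppose that $\mathfrak L_j\le(1+o(1))\lambda_j$ along a subsequence. Then Theorem \ref{tm.equi} and \eqref{eq.weyl}, or Theorem \ref{tm.ana} and {\bf (D)}, give $j\le(\gamma+o(1))j$ for some $\gamma<1$. This is impossible.
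\end{proof}

\section{Examples}

\begin{example}[The circle]
For $d=1$ we have $P(\lambda)\sim N(\lambda)$, so the hypothesis $d\ge2$ is needed. The argument breaks down in the last step of Lemma \ref{lm.AH}, since then $s=\nu=1$.
\end{example}

\begin{example}[Contact manifolds and Carnot groups]
Theorem \ref{tm.main} applies to every closed contact sub-Riemannian manifold, in particular to closed strictly pseudoconvex CR manifolds of dimension $3$, $5$ and $7$. It also applies to bounded open subsets of every Carnot group of dimension at least two. This includes the four groups left open in \cite{fh}, the Engel group and all free Carnot groups on at least two generators. Pansu's conjecture is not needed.
\end{example}

\begin{example}[Grushin and Martinet structures]
Consider
\[
\partial_x^2+(\sin x)^{2q}\partial_y^2\quad\text{on }{\mathbb T}^2\ \ (q=1,2,\dots),\qquad
\partial_x^2+(\partial_y+\sin^2x\,\partial_z)^2\quad\text{on }{\mathbb T}^3 .
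\]
In these cases the local Weyl measure is carried by the singular set \cite{cht2}. Theorem \ref{tm.main}, applied to compact parts of the regular region, therefore concerns only a vanishing fraction of the spectrum. Theorem \ref{tm.main2} nevertheless gives Pleijel's theorem for these operators, and for every real analytic choice of metric and measure on the same distributions.
\end{example}

\end{document}
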